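\documentclass[12pt,reqno]{amsart}

\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\|{#1}\|}
\newcommand{\A}{\mathcal{A}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\N}{\mathcal{N}}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Stable solutions with arbitrary nonlinearities]{Boundedness up to the boundary of stable solutions to $p$-Laplace equations with arbitrary nonlinearities}
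\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study stable solutions of $-\Delta_pu=f(u)$ in a smooth bounded domain of $\R^n$. For $p\geq2$ and in the optimal dimension range $n<p+4p/(p-1)$, we prove a H\"older a priori estimate valid for every $f\in C^1$. It holds in the interior and, for zero Dirichlet data, up to the boundary. Earlier results for $p>2$ in this range needed $f\geq0$ and, for the global bound, a strictly convex domain. As a consequence, extremal solutions are bounded with no convexity assumption on the nonlinearity or on the domain.

For $1<p<2$ we obtain the same conclusions when $n\leq\min\{5p+\e_0,9\}$, where $\e_0>0$ is a universal constant. The optimal range remains open in this case.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$, $n\geq2$, be a smooth bounded domain, $p\in(1,+\infty)$, and $f\in C^1(\R)$. This paper deals with the equation
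\begin{equation}\label{eq}
-\Delta_pu=-\diver(\abs{\nabla u}^{p-2}\nabla u)=f(u)\qquad\text{in }\Omega
\end{equation}
and with the Dirichlet problem
\begin{equation}\label{dir}
\left\{\begin{array}{rcll}
-\Delta_pu&=&f(u)&\quad\text{in }\Omega\\
u&=&0&\quad\text{on }\partial\Omega.
\end{array}\right.
\end{equation}
Both $u$ and $f$ may change sign. A weak solution $u\in W^{1,p}(\Omega)$ is called \emph{regular} if $f(u)\in L^\infty(\Omega)$. By \cite{DiB,T,L}, regular solutions of \eqref{eq} are locally $C^{1,\beta}$, and those of \eqref{dir} belong to $C^{1,\beta}(\overline\Omega)$.

We call a regular solution \emph{stable} if
\begin{equation}\label{stab}
Q(\xi):=\int_{\{\nabla u\neq0\}}\Big(\abs{\nabla u}^{p-2}\abs{\nabla\xi}^2+(p-2)\abs{\nabla u}^{p-4}(\nabla u\cdot\nabla\xi)^2-f'(u)\xi^2\Big)\,dx\geq0
\end{equation}
for all $\xi\in C_c^1(\Omega\cap\{\nabla u\neq0\})$. The usual definition, found in \cite{CasSa,M,CMS}, requires \eqref{stab} for a larger class of test functions. Our results therefore apply to solutions that are stable in that sense.

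It is expected that stable solutions satisfy an $L^\infty$ a priori bound for all $C^1$ nonlinearities as soon as
\begin{equation}\label{optimal}
n<p+\frac{4p}{p-1};
\end{equation}
see \cite{M}. We prove this for every $p\geq2$, both in the interior and at the boundary. For $p<2$ we prove it only in a smaller range of dimensions.

\subsection{Known results}
The problem comes from the study of
\begin{equation}\label{gelfand}
-\Delta_pu=\lambda f(u)\quad\text{in }\Omega,\qquad u>0\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega,
\end{equation}
where $\lambda>0$ and $f\in C^1([0,+\infty))$ satisfies
\begin{equation}\label{hyp}
f(0)>0,\qquad f'\geq0,\qquad\lim_{t\to+\infty}\frac{f(t)}{t^{p-1}}=+\infty.
\end{equation}
By \cite{CSa}, there is $\lambda^*\in(0,+\infty)$ such that \eqref{gelfand} has a minimal regular solution $u_\lambda$ for $\lambda<\lambda^*$ and no regular solution for $\lambda>\lambda^*$. The functions $u_\lambda$ are stable and increase with $\lambda$. The question is whether their limit $u^*$ as $\lambda\uparrow\lambda^*$ is bounded. For $f(u)=e^u$, Garc\'ia Azorero, Peral, and Puel \cite{GP,GPP} showed that it is bounded under \eqref{optimal}, and unbounded in a ball when \eqref{optimal} fails.

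We begin with the Laplacian, for which \eqref{optimal} means $n\leq9$. In these dimensions, Cabr\'e, Figalli, Ros-Oton, and Serra \cite{CFRS} proved an interior H\"older estimate for $f\geq0$. They also proved a global one when $f$ is nonnegative, nondecreasing, and convex. Interior bounds without a sign condition are due to Cabr\'e \cite{C,C1} for $n\leq4$, to Peng, Zhang, and Zhou \cite{PZZ2} for $n\leq5$, and very recently to Huang, Zhou, and Zou \cite{HZZ} for $n\leq9$. Whether the three hypotheses on $f$ can be relaxed at the boundary is listed as an open problem in \cite[3.5.5]{C2}. A forthcoming work on boundary regularity for semilinear equations with sign-changing nonlinearities is announced in \cite{HZZ}.

For general $p$, the radial case was solved in the range \eqref{optimal} by Cabr\'e, Capella, and Sanch\'on \cite{CCaSa}. In general domains, and under \eqref{hyp} and a convexity condition on $f$, Sanch\'on \cite{San,San1} proved that $u^*$ is bounded if $p\geq2$ and $n<p+p/(p-1)$, or if $p<2$ and $n\leq p+\frac{2p}{p-1}(1+\sqrt{2-p})$. Castorina and Sanch\'on \cite{CasSa} reached $n\leq p+2$ in strictly convex domains. Miraglio \cite{M} then obtained an interior $L^\infty$ bound for every $f\in C^1$ when
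\begin{equation}\label{miraglio}
4\leq n<\tfrac12\Big(\sqrt{(p-1)(p+7)}+p+5\Big),\qquad\text{or}\qquad n=3\ \text{ and }\ p<3,
\end{equation}
together with a global bound for positive $f$ in strictly convex domains.

Cabr\'e, Miraglio, and Sanch\'on \cite{CMS} proved an interior H\"older estimate for $f\geq0$, in the range \eqref{optimal} if $p\geq2$ and for $n<5p$ if $p<2$. Luo \cite{Luo} has extended it to variable coefficients, under the same conditions on $f$ and $n$.\footnote{A further recent paper, by Peng, Shi, and Zou, is cited in \cite{HZZ} in connection with the $p$-Laplacian. We have not been able to consult it.} The global bound in \cite{CMS} again needs a strictly convex domain. Both boundary regularity and the removal of the sign condition are left there as open questions.

\subsection{New results and strategy of the proof}
Our main theorem answers these two questions, in the optimal range of dimensions when $p\geq2$. We write $K_\delta:=\{x\in\Omega:\dist(x,\partial\Omega)\geq\delta\}$.

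\begin{theorem}\label{thm_main}
There is a universal constant $\e_0>0$ with the following property. Let $f$ be any $C^1$ function, $\Omega\subset\R^n$ a smooth bounded domain, and $u$ a regular stable solution of \eqref{eq}. Suppose that
\begin{equation}\label{condition}
\begin{aligned}
&p\geq2\quad\text{and}\quad n<p+\frac{4p}{p-1};\\
\text{or}\quad&1<p<2\quad\text{and}\quad n\leq\min\{5p+\e_0,\,9\}.
\end{aligned}
\end{equation}
Then the following statements hold for some $\alpha\in(0,1)$ depending only on $n$ and $p$.
\begin{itemize}
\item[(i)] For every $\delta>0$,
\begin{equation}\label{interior}
\norm{u}_{C^\alpha(K_\delta)}\leq C\big(\norm{u}_{L^1(\Omega)}+\norm{\nabla u}_{L^p(\Omega\setminus K_\delta)}\big).
\end{equation}
\item[(ii)] If $u$ solves the Dirichlet problem \eqref{dir}, then
\begin{equation}\label{global}
\norm{u}_{C^\alpha(\overline\Omega)}\leq C\norm{\nabla u}_{L^p(\Omega)}.
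\end{equation}
\item[(iii)] If $u\geq0$ solves \eqref{dir}, and $f$ is nonnegative and nondecreasing in $[0,+\infty)$, then
\begin{equation}\label{globalL1}
\norm{u}_{C^\alpha(\overline\Omega)}+\norm{\nabla u}_{L^p(\Omega)}\leq C\norm{u}_{L^1(\Omega)}.
\end{equation}
\end{itemize}
The constants $C$ depend only on $\Omega$ and $p$, and in {\rm(i)} also on $\delta$.
\end{theorem}

\begin{corollary}\label{cor}
Let $\Omega$ be any smooth bounded domain, and assume \eqref{hyp} and \eqref{condition}. Then $u^*$ is bounded, and it is a regular solution of \eqref{gelfand} with $\lambda=\lambda^*$.
\end{corollary}

To our knowledge, parts (ii) and (iii) and the corollary are new also for $p=2$.

\begin{remark}
For $p\geq2$ the range \eqref{condition} cannot be enlarged, by the example in \cite{GPP}. It contains \eqref{miraglio} for every $p>1$. For general $f$, the gradient term in \eqref{interior} cannot be dropped, already when $p=2$; see \cite{V}.

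For $1<p<2$ the theorem falls short of \eqref{optimal}. It does pass the bound $n<5p$ of \cite{CMS}, which is therefore not the true threshold, but $\e_0$ comes from a compactness argument and is not explicit. We do not know whether the result holds in the remaining dimensions.
\end{remark}

The theorem follows from a local estimate which treats interior and boundary points together. Given $\omega\in[0,1/10]$, we say that $(D,u)$ is an \emph{$\omega$-flat pair} if $u\in C^1(\overline D)$ is a stable solution of $-\Delta_pu=f(u)$ in $D$, for some $f\in C^1(\R)$, and one of the following holds:
\begin{itemize}
\item[(a)] $D=B_1$;
\item[(b)] $D=B_1\cap\{x_n>\gamma(x')\}$ and $u=0$ on $B_1\cap\{x_n=\gamma(x')\}$, where $\gamma\in C^3$ satisfies $\gamma(0)=0$, $\nabla\gamma(0)=0$, and $\abs{D^2\gamma}+\abs{D^3\gamma}\leq\omega$ for $\abs{x'}\leq1$.
\end{itemize}
We set $z:=0$ in case (a) and $z(x'):=x'\cdot\nabla\gamma(x')-\gamma(x')$ in case (b), and define
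\begin{equation}\label{defY}
Y(x):=x+z(x')e_n,\qquad w:=Y\cdot\nabla u,\qquad\Theta(r):=r^{p-n}\int_{D\cap B_r}\abs{\nabla u}^p\,dx.
\end{equation}
The field $Y$ is the generator of dilations, corrected so as to be tangent to the boundary. We also fix a radial function $\zeta\in C_c^\infty(B_1)$ with $0\leq\zeta\leq1$ and $\zeta=1$ in $B_{1/2}$.

\begin{proposition}\label{prop_main}
Let $n\geq2$, let $I\subset(1,+\infty)$ be compact, and let $\e>0$. There exist $\theta\in(0,1/8)$ and $C_\e$, depending only on $n$, $I$, and $\e$, such that for every $p\in I$ and every $\omega$-flat pair,
\begin{equation}\label{main_ineq}
\Theta(\theta)\leq(\e+C_\e\omega^2)\,\Theta(1)+C_\e\,Q(w\zeta).
\end{equation}
\end{proposition}

Thus, in every dimension, the rescaled energy decays at each scale where $w\zeta$ is almost a null direction of the second variation. Condition \eqref{condition} is used only to show that such scales exist.

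To prove the proposition we measure $f(u)$ in the norm dual to $Q^{1/2}$. Since the linearized operator maps $x\cdot\nabla u$ to $pf(u)$, this norm is controlled by $Q(w\zeta)^{1/2}$. We show that $u$ is almost $p$-harmonic in each interior ball where the norm is small. The squares of these local norms can be added over disjoint balls. A Whitney covering and Hardy's inequality then give that $u$ is almost $p$-harmonic up to the boundary. In this way no curvature estimate at the boundary is needed, and neither are moving planes.

Several ingredients come from earlier work. Test functions of the form $(x\cdot\nabla u)\eta$ are the basis of \cite{CCaSa,CFRS,CMS}. The identity for $\abs{\nabla u}\varphi$ in Lemma~\ref{lem_SZ} goes back to Sternberg and Zumbrun \cite{SZ} and, for the $p$-Laplacian, to Farina, Sciunzi, and Valdinoci \cite{FSV}. In the interior, the closest argument to ours is that of \cite{HZZ} for $p=2$. It also writes terms containing $f(u)$ as divergences by the Riesz representation theorem, uses the weak $(1,1)$ estimate and the field $\abs{\nabla u}\nabla u$, and selects a good scale by averaging. The compactness criterion in Lemma~\ref{lem_allard} is a form of Allard's strong constancy lemma \cite{A}; see also \cite{DPR}.

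\section{Test functions in the stability inequality}\label{sec_test}

In this section $D$ is a bounded open set and $u\in C^1(\overline D)$ is a stable solution in $D$. We write
\[
g:=\abs{\nabla u},\qquad W:=g^{p-2}\nabla u,\qquad D_+:=D\cap\{g>0\},
\]
and, in $D_+$,
\[
\nu:=\frac{\nabla u}{g},\qquad\A:=g^{p-2}\big(\mathrm{Id}+(p-2)\nu\otimes\nu\big),\qquad\abs{y}_\nu^2:=\abs y^2+(p-2)(y\cdot\nu)^2.
\]
The norm $\abs\cdot_\nu$ is comparable to the Euclidean one. We sum over repeated indices and set $p'=p/(p-1)$. Integrals with no domain indicated are taken over $D$, or over $D_+$ when the integrand is defined only there.

The bilinear form associated with $Q$ is
\[
Q(v,\xi)=\int_{D_+}\big(\A\nabla v\cdot\nabla\xi-f'(u)v\xi\big)\,dx.
\]
Expanding the integrands, we have
\begin{equation}\label{product}
Q(v\varphi)=Q(v,v\varphi^2)+\int v^2\,\A\nabla\varphi\cdot\nabla\varphi\,dx
\end{equation}
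whenever the integrals converge. The equation is nondegenerate in $D_+$, so $u\in C^2(D_+)$ and $\partial_iW=\A\nabla u_i$ there. Differentiating the equation gives $Q(u_i,\xi)=0$ for all Lipschitz $\xi$ with compact support in $D_+$. By mollification, \eqref{stab} also holds for such $\xi$.

Let $\HH$ be the vector space of those $\xi\in C(\overline D)$ which vanish on $\overline D\setminus D_+$, are locally Lipschitz in $D_+$, and satisfy $\int g^{p-2}\abs{\nabla\xi}^2dx<\infty$. For $\xi\in\HH$ and $t>0$, the truncation
\[
T_t\xi:=\operatorname{sign}(\xi)\,(\abs\xi-t)_+
\]
is Lipschitz with compact support in $D_+$. Letting $t\to0$, we obtain
\begin{equation}\label{onH}
Q(\xi)\geq0\qquad\text{and}\qquad\int W\cdot\nabla\xi\,dx=\int f(u)\xi\,dx\qquad\text{for all }\xi\in\HH.
\end{equation}
In particular, $Q$ satisfies the Cauchy--Schwarz inequality on $\HH$.

\begin{lemma}\label{lem_field}
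Let $X\in C^2(\overline D;\R^n)$ satisfy $X\cdot\nabla u=0$ on $\partial D$, and write $(DX)_{ij}=\partial_jX^i$. Then $X\cdot\nabla u\in\HH$ and, for every $\xi\in\HH$,
\begin{equation}\label{bilinear}
Q(X\cdot\nabla u,\xi)=\int\Big(\big(\A\,DX^T\nabla u+DX\,W\big)\cdot\nabla\xi+\xi\,W\cdot\nabla\diver X\Big)\,dx.
\end{equation}
\end{lemma}

\begin{proof}
Set $v=X\cdot\nabla u$, and let first $\xi$ be Lipschitz with compact support in $D_+$. Subtracting $Q(u_i,X^i\xi)=0$ from $Q(v,\xi)$, we find
\[
Q(v,\xi)=\int\big(u_i\,\A\nabla X^i\cdot\nabla\xi-\xi\,\partial_iW\cdot\nabla X^i\big)\,dx.
\]
An integration by parts in the last term gives \eqref{bilinear}. The choice $\xi=T_tv$ yields
\[
\int_{\{\abs v>t\}}g^{p-2}\abs{\nabla v}^2\,dx\leq C+C\int_{\{\abs v>t\}}g^{p-1}\abs{\nabla v}\,dx,
\]
where $C$ depends on $u$, $f$, and $X$, but not on $t$. By Young's inequality, $v\in\HH$. For a general $\xi\in\HH$, apply \eqref{bilinear} to $T_t\xi$ and let $t\to0$.
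\end{proof}

We apply the lemma to the fields $e_i$ and $x$, multiplied by cut-off functions. It shows that $g^{p-2}\abs{D^2u}^2$ is integrable in $K\cap D_+$ for every compact $K\subset D$, a fact known from \cite{DS}. It also shows that, if $\xi\in\HH$ has compact support in $D$, then
\begin{equation}\label{jacobi}
Q(u_i,\xi)=0\qquad\text{and}\qquad Q(x\cdot\nabla u,\xi)=p\int f(u)\xi\,dx.
\end{equation}

If $\psi$ is a $C^1$ function, then $g^p\psi(x,\nu)$, extended by zero outside $D_+$, is continuous. Its gradient in $D_+$ is bounded by $C(g^p+g^{p-1}\abs{D^2u})$. Truncating with $T_t$, we see that it belongs to $W^{1,1}_{\rm loc}(D)$, and that its weak gradient is the pointwise one extended by zero. We use this without further mention. For instance, \eqref{onH} with $\xi=u_j\phi$ gives
\begin{equation}\label{stress}
\int f(u)u_j\phi\,dx=\int g^p\Big(\nu^j\,\nu\cdot\nabla\phi-\frac1p\,\partial_j\phi\Big)\,dx\qquad\text{for }\phi\in C_c^1(D).
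\end{equation}

Let $\mathcal F$ be the space of bounded functions $\varphi$ on $D_+$ which are locally Lipschitz, vanish outside a compact subset of $D$, and satisfy $\int g^p\abs{\nabla\varphi}^2dx<\infty$.

\begin{lemma}\label{lem_SZ}
If $\varphi\in\mathcal F$, then $u_i\varphi$ and $g\varphi$ belong to $\HH$, and
\begin{gather}
Q(u_i\varphi)=\int g^p(\nu^i)^2\abs{\nabla\varphi}_\nu^2\,dx\qquad\text{for each }i,\label{Qi}\\
Q(g\varphi)+\int g^p\varphi^2\sum_{i=1}^n\abs{\nabla\nu^i}_\nu^2\,dx=\int g^p\abs{\nabla\varphi}_\nu^2\,dx.\label{SZ}
\end{gather}
\end{lemma}

\begin{proof}
The local integrability of $g^{p-2}\abs{D^2u}^2$ shows that $g\varphi$, $u_i\varphi$, and $u_i\varphi^2$ are in $\HH$. Identity \eqref{Qi} follows from \eqref{product} and \eqref{jacobi}. Since $u_i\varphi=g\varphi\nu^i$, $\abs\nu=1$, and $\nu^i\nabla\nu^i=0$, the sum of $Q(u_i\varphi)$ over $i$ equals the left-hand side of \eqref{SZ}.
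\end{proof}

\begin{lemma}\label{lem_dilation}
Let $(D,u)$ be an $\omega$-flat pair and $\eta$ a Lipschitz function with compact support in $B_1$. Then $w\eta\in\HH$ and
\begin{equation}\label{dilation}
Q(w\eta)=\int g^p\Big((x\cdot\nu)^2\abs{\nabla\eta}_\nu^2+p\,(x\cdot\nu)\,\nu\cdot\nabla(\eta^2)-(n-p)\eta^2-x\cdot\nabla(\eta^2)\Big)\,dx+R,
\end{equation}
where
\[
\abs R\leq C(n,p)\,\omega\int g^p\abs x\big(\abs\eta+\abs x\abs{\nabla\eta}\big)^2\,dx.
\]
\end{lemma}

\begin{proof}
In case (b), the function $d(x):=x_n-\gamma(x')$ satisfies $Y\cdot\nabla d=d$. Hence $Y$ is tangent to $\{d=0\}$, and $w$ vanishes there. In both cases we may therefore apply Lemma~\ref{lem_field} to the product of $Y$ with a cut-off equal to $1$ near the support of $\eta$. Since $\abs w\leq Cg$, it follows that $w\eta$ and $w\eta^2$ are in $\HH$.

Write $M=DY$, $\partial_Y=Y\cdot\nabla$, $G=\A M^T\nabla u+MW$, and $S=\nabla u\cdot MW$. As $\diver Y=n$, formulas \eqref{product} and \eqref{bilinear} give
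\[
Q(w\eta)=\int\big(w^2\A\nabla\eta\cdot\nabla\eta+w\,G\cdot\nabla(\eta^2)+\eta^2G\cdot\nabla w\big)\,dx.
\]
In $D_+$ we have $\nabla w=M^T\nabla u+\partial_Y\nabla u$ and $\A\,\partial_Y\nabla u=\partial_YW$. Thus
\[
G\cdot\nabla w=G\cdot M^T\nabla u-\nabla u\cdot(\partial_YM)W+\partial_YS.
\]
In particular $\eta^2\partial_YS$ is integrable in $D_+$. Moreover,
\[
\int\eta^2\partial_YS\,dx=-\int S\big(n\eta^2+Y\cdot\nabla(\eta^2)\big)\,dx.
\]
To justify this, replace $S$ by $T_tS$, which is locally Lipschitz in $D$, integrate by parts, and let $t\to0$. In case (b) we also insert a factor $\chi(d/t)$, with $\chi$ smooth, $\chi=0$ in $[0,1]$, and $\chi=1$ in $[2,+\infty)$. It leaves no error in the limit, because $\partial_Y[\chi(d/t)]=(d/t)\chi'(d/t)$ is bounded and supported in $\{d\leq2t\}$.

We have shown that $Q(w\eta)$ is the integral of
\[
w^2\A\nabla\eta\cdot\nabla\eta+w\,G\cdot\nabla(\eta^2)+\eta^2\big(G\cdot M^T\nabla u-\nabla u\cdot(\partial_YM)W\big)-S\big(n\eta^2+Y\cdot\nabla(\eta^2)\big).
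\]
If $Y=x$, then $G=pW$ and $S=g^p$, and this is the integrand in \eqref{dilation}. In general, the bound on $R$ follows from $\abs{Y-x}\leq C\omega\abs x^2$ and $\abs{M-\mathrm{Id}}+\abs{\partial_YM}\leq C\omega\abs x$.
\end{proof}

\section{Proof of the local estimate}\label{sec_local}

In this section we prove Proposition~\ref{prop_main}. The exponent $p$ lies in a fixed compact set $I\subset(1,+\infty)$. Constants $C$ depend only on $n$ and $I$, unless a subscript indicates otherwise.

We measure the size of $f(u)$ in two ways. For an open set $O\subset D$, let
\[
\norm{f(u)}_{*,O}:=\sup\Big\{\int f(u)\phi\,dx:\ \phi\in C_c^\infty(O),\ \norm{\nabla\phi}_{L^p(O)}\leq1\Big\}.
\]
The equation gives $\norm{f(u)}_{*,O}^{p'}\leq\int_Og^p\,dx$. For a ball $B\subset D$, let $\N(B)\in[0,+\infty]$ be the smallest constant such that
\[
\Big|\int f(u)\xi\,dx\Big|\leq\N(B)\,Q(\xi)^{1/2}\qquad\text{for all }\xi\in\HH\text{ with compact support in }B.
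\]
We denote by $tB$ the ball concentric with $B$ whose radius is $t$ times that of $B$.

\begin{lemma}\label{lem_key}
For every $\e>0$ there is $C_\e$ such that, for every stable solution $u\in C^1(\overline D)$ and every ball $B\subset D$,
\begin{equation}\label{key}
\norm{f(u)}_{*,\frac12B}^{p'}\leq\e\int_Bg^p\,dx+C_\e\,\N(B)^2.
\end{equation}
\end{lemma}

\begin{proof}
The class of stable solutions, with $f$ arbitrary, is invariant under translations, dilations, and multiplication by positive constants. The three terms in \eqref{key} scale in the same way under these operations. Hence, if the lemma fails, there are exponents $p_k\to p$ in $I$ and stable solutions of $-\Delta_{p_k}u_k=f_k(u_k)$ in $B_1$ such that
\begin{equation}\label{contra}
\int_{B_1}g_k^{p_k}\,dx=1,\qquad\N_k:=\N_k(B_1)\to0,\qquad\norm{f_k(u_k)}_{*,B_{1/2}}^{p_k'}\geq\e.
\end{equation}

\emph{Step 1. A formula for the gradient of $g^p\psi(\nu)$.} In this step we omit the index $k$. Both terms on the left-hand side of \eqref{SZ} are nonnegative. Therefore
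\begin{equation}\label{curv}
\int_{B_r}g^p\abs{D\nu}^2\,dx\leq C_r\qquad\text{for }r<1,
\end{equation}
and also
\[
\Big|\int f(u)g\varphi\,dx\Big|\leq C\N\Big(\int g^p\abs{\nabla\varphi}^2\,dx\Big)^{1/2}\qquad\text{for }\varphi\in\mathcal F.
\]
By the Riesz representation theorem in $L^2(g^pdx;\R^n)$, there is a vector field $\Xi$ with
\begin{equation}\label{riesz}
\int g^p\abs\Xi^2\,dx\leq C\N^2,\qquad\int f(u)g\varphi\,dx=\int g^p\,\Xi\cdot\nabla\varphi\,dx\quad\text{for }\varphi\in\mathcal F.
\end{equation}

In $D_+$ we have $\nabla g=D^2u\,\nu=(\partial_\nu g)\nu+g\,\partial_\nu\nu$, while the equation reads
\[
(p-1)g^{p-2}\partial_\nu g+g^{p-1}\diver\nu=-f(u).
\]
Combining the two,
\begin{equation}\label{gradg}
\nabla(g^p)=p\,g^p\,\partial_\nu\nu-p'\big(g^p\diver\nu+f(u)g\big)\nu.
\end{equation}
Let $\psi(\nu)$ be one of the nonnegative functions $1,\,1+\nu^1,\dots,1+\nu^n$, and set $m:=g^p\psi(\nu)$. By \eqref{gradg},
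\[
\big|\partial_jm+p'f(u)\,g\,\nu^j\psi(\nu)\big|\leq Cg^p\abs{D\nu}.
\]
For $\phi\in C_c^\infty(B_1)$, the function $\varphi=\phi\,\nu^j\psi(\nu)$ is in $\mathcal F$ by \eqref{curv}. Using it in \eqref{riesz}, we obtain, in the sense of distributions,
\begin{equation}\label{struct}
\partial_jm=b_j+\diver E_j,\qquad\text{with}\quad\abs{b_j}\leq Cg^p\abs{D\nu}(1+\abs\Xi),\quad\abs{E_j}\leq Cg^p\abs\Xi.
\end{equation}

\emph{Step 2. Strong convergence.} By \eqref{contra}, \eqref{curv}, \eqref{riesz}, and the Cauchy--Schwarz inequality, the functions $b_j$ stay bounded in $L^1_{\rm loc}(B_1)$ and $E_j\to0$ in $L^1(B_1)$ as $k\to\infty$. Lemma~\ref{lem_allard} thus applies for each choice of $\psi$. Taking differences, we find a subsequence along which
\[
U_k:=g_k^{p_k-1}\nabla u_k\to U\qquad\text{in }L^1_{\rm loc}(B_1)\text{ and almost everywhere.}
\]
Then $\nabla u_k=\abs{U_k}^{1/p_k-1}U_k$ converges almost everywhere. It also converges in $L^1_{\rm loc}$, since $\abs{\nabla u_k}\leq1+\abs{U_k}$. Its limit is the gradient of a function $h\in W^{1,p}_{\rm loc}(B_1)$, and $U=\abs{\nabla h}^{p-1}\nabla h$.

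\emph{Step 3. The limit is $p$-harmonic.} Test \eqref{struct} with $\phi\in C_c^\infty(B_r)$, $r<1$. All the terms containing $\Xi$ tend to zero. Using \eqref{curv}, we get
\[
\Big|\int U\,\partial_j\phi\,dx\Big|\leq C\limsup_{k\to\infty}\int g_k^{p_k}\abs{D\nu_k}\abs\phi\,dx\leq C_r\Big(\int\abs U\phi^2\,dx\Big)^{1/2}.
\]
Hence $DU=\abs U\Lambda$ in $B_r$, for some matrix field $\Lambda\in L^2(B_r,\abs Udx)$. It follows that the fields $U/\sqrt{t+\abs U}$ are bounded in $W^{1,2}(B_r)$, uniformly in $t>0$. Therefore
\[
V:=\abs U^{-1/2}U=\abs{\nabla h}^{\frac p2-1}\nabla h\in W^{1,2}_{\rm loc}(B_1).
\]
Next, write \eqref{stress} for $u_k$. By \eqref{Qi}, its left-hand side is at most $C\N_k\norm{\nabla\phi}_{L^\infty}$ in absolute value. Passing to the limit with Step 2, we find $p\diver(V\otimes V)=\nabla\abs V^2$. By Lemma~\ref{lem_stationary}, $h$ is $p$-harmonic in $B_1$.

\emph{Step 4. Conclusion.} The field $Z=\abs{\nabla h}^{p-2}\nabla h$ is divergence free, and it is bounded in $B_{1/2}$ by \cite{DiB,T}. Hence
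\[
\norm{f_k(u_k)}_{*,B_{1/2}}^{p_k'}\leq\int_{B_{1/2}}\abs{W_k-Z}^{p_k'}\,dx.
\]
The integrand tends to zero almost everywhere. It is bounded by a fixed multiple of $1+\abs{U_k}$, which converges in $L^1(B_{1/2})$. So the integral tends to zero, contradicting \eqref{contra}.
\end{proof}

We now carry this interior estimate up to the boundary.

\begin{lemma}\label{lem_whitney}
For every $\e>0$ there is $C_\e$ such that every $\omega$-flat pair satisfies
\[
\norm{f(u)}_{*,D\cap B_{1/4}}^{p'}\leq(\e+C_\e\omega^2)\,\Theta(1)+C_\e\,Q(w\zeta).
\]
\end{lemma}

\begin{proof}
In case (a), \eqref{jacobi} and the Cauchy--Schwarz inequality for $Q$ give $p\,\N(B_{1/2})\leq Q(w\zeta)^{1/2}$. It then suffices to apply Lemma~\ref{lem_key} in $B_{1/2}$.

In case (b), let $d(x)=x_n-\gamma(x')$, so that $\abs{\nabla d}\leq2$. By Vitali's covering lemma, there are points $x_j\in D\cap B_{1/4}$ and balls $B^j:=B_{d(x_j)/8}(x_j)$ such that the balls $\frac1{20}B^j$ are disjoint and the balls $\frac14B^j$ cover $D\cap B_{1/4}$. We have $2B^j\subset D\cap B_{1/2}$, and $\frac12d(x_j)\leq d\leq\frac32d(x_j)$ in $2B^j$. Consequently, each $2B^j$ meets at most $C(n)$ of the balls $2B^i$. We claim that
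\begin{equation}\label{sum}
\sum_j\N(B^j)^2\leq C\,Q(w\zeta)+C\omega^2\,\Theta(1).
\end{equation}

Take $\zeta_j\in C_c^\infty(2B^j)$ with $0\leq\zeta_j\leq1$, $\zeta_j=1$ in $B^j$, and $\abs{\nabla\zeta_j}\leq C/d(x_j)$. Set $z_j:=(z-z(x_j'))\zeta_j$. Then $\abs{\nabla z_j}\leq C\omega$, and \eqref{Qi} gives
\begin{equation}\label{err}
Q(z_ju_n)\leq C\omega^2\int_{2B^j}g^p\,dx.
\end{equation}
In $B^j$ we have $x\cdot\nabla u=w\zeta-z_ju_n-z(x_j')u_n$. Thus, by \eqref{jacobi},
\begin{equation}\label{split}
p\int f(u)\xi\,dx=Q(w\zeta,\xi)-Q(z_ju_n,\xi)
\end{equation}
for every $\xi\in\HH$ with compact support in $B^j$. In particular $\N(B^j)$ is finite. We can therefore choose $\xi_j\in\HH$, with compact support in $B^j$, such that
\[
Q(\xi_j)=\N(B^j)^2\qquad\text{and}\qquad\int f(u)\xi_j\,dx\geq\tfrac12\,\N(B^j)^2.
\]
Let $\mathcal J$ be a finite set of indices for which the balls $B^j$ are disjoint, and put $\Sigma:=\sum_{j\in\mathcal J}\N(B^j)^2$. Then $Q(\sum_{j\in\mathcal J}\xi_j)=\Sigma$. Adding \eqref{split} with $\xi=\xi_j$ over $j\in\mathcal J$, and using \eqref{err}, we obtain
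\[
\frac p2\,\Sigma\leq Q(w\zeta)^{1/2}\,\Sigma^{1/2}+C\omega\,\Theta(1)^{1/2}\,\Sigma^{1/2}.
\]
The family $\{B^j\}$ splits into $C(n)$ families of disjoint balls, and \eqref{sum} follows.

Now choose $\chi_j\in C_c^\infty(\frac12B^j)$ with $0\leq\chi_j\leq1$, $\abs{\nabla\chi_j}\leq C/d(x_j)$, and $\sum_j\chi_j=1$ in $D\cap B_{1/4}$. Let $\phi\in C_c^\infty(D\cap B_{1/4})$ satisfy $\norm{\nabla\phi}_{L^p}\leq1$. Hardy's inequality on vertical lines gives
\[
\sum_j\norm{\nabla(\chi_j\phi)}_{L^p}^p\leq C\int\Big(\abs{\nabla\phi}^p+\frac{\abs\phi^p}{d^p}\Big)\,dx\leq C.
\]
Therefore
\[
\int f(u)\phi\,dx\leq\sum_j\norm{f(u)}_{*,\frac12B^j}\norm{\nabla(\chi_j\phi)}_{L^p}\leq C\Big(\sum_j\norm{f(u)}_{*,\frac12B^j}^{p'}\Big)^{1/p'}.
\]
By Lemma~\ref{lem_key}, the last sum is at most $C\e\,\Theta(1)+C_\e\sum_j\N(B^j)^2$. We conclude by \eqref{sum}, after renaming $\e$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_main}]
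Let $O=D\cap B_{1/4}$, and let $h$ minimize $\int_O\abs{\nabla h}^pdx$ in $u+W_0^{1,p}(O)$. Then $h$ is $p$-harmonic and $\int_O\abs{\nabla h}^pdx\leq\Theta(1)$. In case (b), $h$ vanishes on the graph of $\gamma$. The classical interior and boundary H\"older estimates for minimizers, together with the Caccioppoli and Poincar\'e inequalities (see \cite[Chapter 7]{G}), give
\[
\theta^{p-n}\int_{D\cap B_\theta}\abs{\nabla h}^p\,dx\leq C\theta^\beta\,\Theta(1)\qquad\text{for }\theta\in(0,1/8),
\]
where $C$ and $\beta>0$ depend only on $n$ and $I$.

Testing the equations for $u$ and $h$ with $u-h$, we have
\[
\int_O\big(W-\abs{\nabla h}^{p-2}\nabla h\big)\cdot(\nabla u-\nabla h)\,dx\leq2\norm{f(u)}_{*,O}\,\Theta(1)^{1/p}.
\]
This integrand is at least $(g^{p-1}-\abs{\nabla h}^{p-1})(g-\abs{\nabla h})$. So it is nonnegative, and it is at least $g^p/C$ where $g\geq2\abs{\nabla h}$. Hence
\[
\Theta(\theta)\leq C\theta^\beta\,\Theta(1)+C\theta^{p-n}\norm{f(u)}_{*,O}\,\Theta(1)^{1/p}.
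\]
Fix $\theta$ with $C\theta^\beta\leq\e/3$. By Young's inequality, $\Theta(\theta)\leq\frac23\e\,\Theta(1)+C'_\e\norm{f(u)}_{*,O}^{p'}$. Lemma~\ref{lem_whitney}, with $\e/(3C_\e')$ in place of $\e$, now gives \eqref{main_ineq}.
\end{proof}

\section{Proof of the $C^\alpha$ bounds}\label{sec_holder}

Let $(D,u)$ be an $\omega$-flat pair and $r\in(0,1]$. Then $(B_1\cap r^{-1}D,\,u(r\,\cdot))$ is again an $\omega$-flat pair. Under this rescaling, $\Theta(\rho)$ becomes $\Theta(r\rho)$, and $Q(w\zeta)$ becomes $r^{p-n}Q(w\zeta_r)$, where $\zeta_r:=\zeta(\cdot/r)$.

We set $s:=(x\cdot\nu)^2/\abs x^2\in[0,1]$ and
\[
P_a(s):=n-p-2a+2aps-a^2s\big(1+(p-2)s\big).
\]
Wherever $\eta=\abs x^{-a}$, the integrand in \eqref{dilation} equals $-P_a(s)\abs x^{-2a}g^p$.

\begin{lemma}\label{lem_weight}
Let $I\subset(1,n)$ be compact. There exist $\omega_0>0$ and $C$, depending only on $n$ and $I$, with the following property. Let $p\in I$, $a\in(0,n]$, $\tau\in[0,1]$, and $\lambda\in(0,1/2)$. Suppose that $P_a\geq-\tau$ in $[0,1]$ and that $\omega+\tau\log(1/\lambda)\leq\omega_0$. Then every $\omega$-flat pair satisfies
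\[
\sup_{\lambda\leq\rho\leq1}\rho^{-2a}\int_{D\cap B_\rho}g^p\,dx+\int_{D\setminus B_\lambda}\big(P_a(s)+\tau\big)\abs x^{-2a}g^p\,dx\leq C\int_Dg^p\,dx.
\]
\end{lemma}

\begin{proof}
Call $\Sigma$ the supremum, and let $\rho\in[\lambda,1/2]$. Summing over dyadic annuli, we have
\[
\int_D\abs x\max\{\abs x,\rho\}^{-2a}g^p\,dx\leq C\Sigma,\qquad\int_{D\setminus B_\rho}\abs x^{-2a}g^p\,dx\leq C\Sigma\log(1/\lambda).
\]
We use \eqref{dilation} with $\eta=\max\{\abs x,\rho\}^{-a}\zeta$. Since $Q(w\eta)\geq0$, we obtain
\begin{multline*}
(n-p)\rho^{-2a}\int_{D\cap B_\rho}g^p\,dx+\int_{D\setminus B_\rho}\big(P_a(s)+\tau\big)\abs x^{-2a}g^p\,dx\\
\leq C\int_Dg^p\,dx+C\big(\omega+\tau\log(1/\lambda)\big)\Sigma.
\end{multline*}
Both terms on the left are nonnegative, and the radii $\rho\geq1/2$ contribute at most $C\int_Dg^pdx$ to $\Sigma$. Taking the supremum in $\rho$, we get $\Sigma\leq C\int_Dg^pdx$ if $\omega_0$ is small. The choice $\rho=\lambda$ then gives the bound on the weighted integral.
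\end{proof}

The next lemma is where the dimension enters. We allow $p$ to vary slightly, which will produce the constant $\e_0$.

\begin{lemma}\label{lem_decay}
Assume that $1<p_0<n$, $n<p_0+4p_0/(p_0-1)$, and $n\leq5p_0$. There exist $\lambda\in(0,1/2)$ and $\omega>0$, depending only on $n$ and $p_0$, such that, if $\abs{p-p_0}\leq\omega$, every $\omega$-flat pair satisfies
\[
\Theta(\lambda)\leq\tfrac12\,\Theta(1).
\]
\end{lemma}

\begin{proof}
Fix a compact neighborhood $I\subset(1,n)$ of $p_0$, and take $\omega$ so small that $p\in I$. Below, $c$ and $C$ depend only on $n$ and $p_0$. With $a=(n-p)/2$ we have
\[
P_a(s)=as\Big((1-s)\,\frac{5p-n}2+s\,\frac{4p-(p-1)(n-p)}2\Big).
\]
By our hypotheses, $P_a(s)\geq cs^2$ in $[0,1]$ when $p=p_0$. Hence $P_a(s)\geq cs^2-C\omega$ when $\abs{p-p_0}\leq\omega$.

Set $L:=\log(1/\lambda)$, and assume that $L\geq2$ and that $\omega L$ is small. We apply Lemma~\ref{lem_weight}, with $\tau=C\omega$, to the pair and to its rescalings. This gives
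\begin{equation}\label{almost}
\Theta(\rho)\leq C\,\Theta(r)\qquad\text{for }\lambda\leq\rho\leq r\leq1,
\end{equation}
as well as $\int_{D\setminus B_\lambda}s^2\abs x^{p-n}g^pdx\leq C\Theta(1)$. By \eqref{almost}, we also have $\int_{D\setminus B_\lambda}\abs x^{p-n}g^pdx\leq CL\,\Theta(1)$. The Cauchy--Schwarz inequality then yields
\begin{equation}\label{sbound}
\int_{D\setminus B_\lambda}s\,\abs x^{p-n}g^p\,dx\leq C\sqrt L\,\Theta(1).
\end{equation}

Let $J(r):=r^{p-n}\int\zeta_r^2g^p\,dx$. Then $0\leq J\leq\Theta$ and
\[
rJ'(r)=-r^{p-n}\int\big((n-p)\zeta_r^2+x\cdot\nabla(\zeta_r^2)\big)g^p\,dx.
\]
Take $\eta=\zeta_r$ in \eqref{dilation}. Since $\zeta_r$ is radial, the first two terms in the parentheses are bounded by $Cs$, and they vanish outside $B_r\setminus B_{r/2}$. Therefore
\[
r^{p-n}Q(w\zeta_r)\leq rJ'(r)+C\int_{D\cap(B_r\setminus B_{r/2})}s\,\abs x^{p-n}g^p\,dx+C\omega r\,\Theta(r).
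\]
We integrate in $dr/r$ over $(\sqrt\lambda,1)$, noting that $\sqrt\lambda/2\geq\lambda$. By \eqref{almost} and \eqref{sbound},
\begin{equation}\label{average}
\int_{\sqrt\lambda}^1r^{p-n}Q(w\zeta_r)\,\frac{dr}r\leq C\sqrt L\,\Theta(1).
\end{equation}
The interval has measure $L/2$ with respect to $dr/r$. So there is $r\in(\sqrt\lambda,1)$ with $r^{p-n}Q(w\zeta_r)\leq CL^{-1/2}\Theta(1)$.

Given $\e>0$, let $\theta$ and $C_\e$ be as in Proposition~\ref{prop_main}, and assume $\lambda\leq\theta^2$. Then $\theta r\geq\lambda$. Applying the proposition at scale $r$, and \eqref{almost} twice, we find
\[
\Theta(\lambda)\leq C\,\Theta(\theta r)\leq C\big(\e+C_\e\omega^2+C_\e L^{-1/2}\big)\Theta(1).
\]
It remains to choose first $\e$, then $\lambda$, and finally $\omega$ small enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
For $n\in\{6,7,8,9\}$, Lemma~\ref{lem_decay} applies with $p_0=n/5\in(1,2)$. Let $\e_0$ be the smallest of the four resulting constants $\omega$.

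\emph{Step 1. Decay of the energy.} We claim that, under \eqref{condition}, there are $\alpha\in(0,1)$, $\omega>0$, and $C$, depending only on $n$ and $p$, such that every $\omega$-flat pair satisfies
\begin{equation}\label{morrey_loc}
\int_{D\cap B_\rho}g^p\,dx\leq C\rho^{n-p+p\alpha}\int_Dg^p\,dx\qquad\text{for }\rho\in(0,1].
\end{equation}

Let first $n>p$. Observe that $p+4p/(p-1)\leq5p$ if $p\geq2$, and $5p<p+4p/(p-1)$ if $p<2$. Hence either Lemma~\ref{lem_decay} applies with $p_0=p$, or else $n\in\{6,7,8,9\}$ and $0<n/5-p\leq\e_0$. In the latter case it applies with $p_0=n/5$. Rescaling and iterating, we get $\Theta(\lambda^k)\leq2^{-k}\Theta(1)$ for all $k$, and \eqref{morrey_loc} follows.

If $n<p$, then \eqref{morrey_loc} is trivial with $\alpha=1-n/p$. If $n=p$, we regard $u$ as a function of one more variable, as in \cite{CFRS,CMS}. Stability is preserved: the new variable adds a nonnegative term to the integrand of \eqref{stab}, and we may apply \eqref{stab} on each slice. We thus obtain an $\omega$-flat pair in dimension $n+1=p+1$, which is covered by the first case. Estimate \eqref{morrey_loc} for this pair at radius $2\rho$ implies \eqref{morrey_loc} for $u$ at radius $\rho\leq1/2$.

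\emph{Step 2. Proof of {\rm(i)}.} We apply \eqref{morrey_loc}, rescaled, in the balls $B_{\delta/4}(y)$ with $y\in K_{\delta/2}$. Morrey's lemma \cite[Theorem 7.19]{GT} gives
\[
\norm u_{C^\alpha(K_\delta)}\leq C\big(\norm u_{L^1(\Omega)}+\norm{\nabla u}_{L^p(\Omega)}\big).
\]
To restrict the last norm to $\Omega\setminus K_\delta$, we use a simple form of the Hardy inequality on level sets from \cite{C1,M}. By \eqref{gradg},
\[
\diver\Big(g^p\big(x-(x\cdot\nu)\nu\big)\Big)=g^p\big(n-1-(x\cdot\nu)\diver\nu+(p-1)\,x\cdot\partial_\nu\nu\big).
\]
We test this with $\eta^2$, where $\eta\in C_c^\infty(\Omega)$ and $\eta=1$ in $K_\delta$. Since $n\geq2$, the Cauchy--Schwarz inequality and \eqref{SZ} give
\[
\int_\Omega\eta^2g^p\,dx\leq C\int_\Omega g^p\big(\eta^2\abs{D\nu}^2+\abs{\nabla\eta}^2\big)\,dx\leq C\int_{\Omega\setminus K_\delta}g^p\,dx.
\]
This proves \eqref{interior}.

\emph{Step 3. Proof of {\rm(ii)}.} There is $r_0>0$, depending only on $\Omega$ and $\omega$, such that for each $y\in\partial\Omega$ the function $u(y+r_0\,\cdot)$ defines, after a rotation, an $\omega$-flat pair. By \eqref{morrey_loc},
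\begin{equation}\label{morrey}
\int_{\Omega\cap B_\rho(y)}g^p\,dx\leq C\rho^{n-p+p\alpha}\int_\Omega g^p\,dx
\end{equation}
for all $y\in\partial\Omega$ and $\rho\leq\operatorname{diam}\Omega$. Any ball $B_\rho(y)$ which meets $\partial\Omega$ lies in a ball of radius $2\rho$ centered on $\partial\Omega$, so \eqref{morrey} holds for it too. If $y\in\Omega$ and $\rho\leq\rho_y:=\dist(y,\partial\Omega)$, we first use \eqref{morrey_loc} in $B_{\rho_y}(y)$, and then enclose this ball in one of radius $2\rho_y$ centered on $\partial\Omega$. Thus \eqref{morrey} holds for all $y\in\R^n$. Morrey's lemma, applied to the extension of $u$ by zero, gives \eqref{global}.

\emph{Step 4. Proof of {\rm(iii)}.} Let $F(t)=\int_0^tf$. Our hypotheses give $0\leq F(u)\leq uf(u)$, while $\int_\Omega uf(u)\,dx=\int_\Omega g^p\,dx$ by the equation. By \eqref{stress}, the tensor
\[
g^p\,\nu\otimes\nu-\Big(\frac1p\,g^p-F(u)\Big)\mathrm{Id}
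\]
is divergence free in $\Omega$. It is also continuous in $\overline\Omega$. Let $X$ be a smooth field equal to the outer unit normal on $\partial\Omega$. The divergence theorem gives the Pohozaev identity
\[
\frac1{p'}\int_{\partial\Omega}g^p\,d\sigma=\int_\Omega\Big(g^p\,\nu\cdot DX\nu-\Big(\frac1p\,g^p-F(u)\Big)\diver X\Big)\,dx\leq C\int_\Omega g^p\,dx.
\]
Applying the divergence theorem also to $W$, we deduce
\begin{equation}\label{mass}
\int_\Omega f(u)\,dx\leq\int_{\partial\Omega}g^{p-1}\,d\sigma\leq C\norm{\nabla u}_{L^p(\Omega)}^{p-1}.
\end{equation}

Set $M:=\max u$, which we may assume positive. By \eqref{mass},
\[
\norm{\nabla u}_{L^p(\Omega)}^p=\int_\Omega uf(u)\,dx\leq CM\norm{\nabla u}_{L^p(\Omega)}^{p-1}.
\]
Together with \eqref{global}, this yields
\begin{equation}\label{byM}
\norm u_{C^\alpha(\overline\Omega)}+\norm{\nabla u}_{L^p(\Omega)}\leq CM.
\end{equation}
Hence $u\geq M/2$ in a ball centered at a maximum point, whose radius depends only on $\Omega$ and $p$. This ball lies in $\Omega$, because $u=0$ on $\partial\Omega$. Thus $M\leq C\norm u_{L^1(\Omega)}$, and \eqref{globalL1} follows.
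\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We extend $f$ to a $C^1$ function on $\R$ and apply Step 4 above to $u_\lambda$, for $\lambda\in(\lambda^*/2,\lambda^*)$. Let $M_\lambda=\max u_\lambda$. Since $u_\lambda\geq M_\lambda/2$ in a ball of fixed radius, \eqref{mass} and \eqref{byM} give
\[
\lambda f(M_\lambda/2)\leq C\int_\Omega\lambda f(u_\lambda)\,dx\leq CM_\lambda^{p-1}.
\]
By \eqref{hyp}, $M_\lambda$ stays bounded as $\lambda\uparrow\lambda^*$. Then $u_\lambda$ is bounded in $C^{1,\beta}(\overline\Omega)$ by \cite{L}, and we can pass to the limit in \eqref{gelfand}.
\end{proof}

\begin{remark}
For $p\geq2$ the argument also gives information in the remaining dimensions $n\geq p+4p/(p-1)$. Take $a=1+\sqrt{(n-1)/(p-1)}$. Then $P_a$ is concave, $P_a(1)=0$, and $P_a(0)=n-p-2a\geq0$. So Lemma~\ref{lem_weight} applies with $\tau=0$ and every $\lambda$. Arguing as in Step 3, we see that every regular stable solution of \eqref{dir} satisfies
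\[
\int_{\Omega\cap B_\rho(y)}\abs{\nabla u}^p\,dx\leq C(\Omega,p)\,\rho^{2+2\sqrt{\frac{n-1}{p-1}}}\int_\Omega\abs{\nabla u}^p\,dx
\]
for all balls $B_\rho(y)$. When $n=p+4p/(p-1)$ the exponent equals $n-p$. Poincar\'e's inequality then bounds the BMO seminorm of $u$, extended by zero, by $C\norm{\nabla u}_{L^p(\Omega)}$. For $p=2$, the interior versions of these bounds are in \cite{PZZ1,HZZ}.
\end{remark}

\appendix
\section{}

We prove here the two auxiliary results used in Lemma~\ref{lem_key}. The first one is known in essence \cite{A,DPR}.

\begin{lemma}\label{lem_allard}
Let $m_k\geq0$ be bounded in $L^1(B_1)$. Assume that $\partial_jm_k=b_{k,j}+\diver E_{k,j}$ in distributions for $j=1,\dots,n$, where $b_{k,j}$ is bounded in $L^1_{\rm loc}(B_1)$ and $E_{k,j}\to0$ in $L^1_{\rm loc}(B_1)$. Then a subsequence of $m_k$ converges in $L^1_{\rm loc}(B_1)$.
\end{lemma}

\begin{proof}
Multiplying $m_k$ by a nonnegative cut-off preserves the hypotheses, with new $b_{k,j}$ and $E_{k,j}$. So we may assume that all the functions are supported in a fixed compact subset of $B_1$. We may also assume that they are smooth, after a mollification which changes $m_k$ by less than $1/k$ in $L^1$.

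If $\Phi$ is the fundamental solution of the Laplacian, then
\[
m_k=\partial_j\Phi*b_{k,j}+\partial_j\Phi*\diver E_{k,j}.
\]
Since $\nabla\Phi\in L^1_{\rm loc}(\R^n)$, the first term is precompact in $L^1(B_2)$ by the Riesz--Kolmogorov criterion. Let $m$ be its limit along a subsequence. The second term tends to zero in distributions. It also tends to zero in measure, by the weak $(1,1)$ estimate of Calder\'on and Zygmund.

Thus $m_k\to m$ in $B_2$, both in measure and in distributions. In particular $m\geq0$, $m=0$ outside $B_1$, and $\int m_k\to\int m$. Since $0\leq(m-m_k)_+\leq m$, dominated convergence gives
\[
\int_{B_2}\abs{m_k-m}\,dx=\int_{B_2}(m_k-m)\,dx+2\int_{B_2}(m-m_k)_+\,dx\to0.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem_stationary}
Let $p>1$, $h\in W^{1,p}_{\rm loc}(B_1)$, and $V=\abs{\nabla h}^{\frac p2-1}\nabla h$. If $V\in W^{1,2}_{\rm loc}(B_1)$ and $p\diver(V\otimes V)=\nabla\abs V^2$, then $h$ is $p$-harmonic.
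\end{lemma}

\begin{proof}
We must show that $Z:=\abs V^{1-2/p}V=\abs{\nabla h}^{p-2}\nabla h$ is divergence free. Expanding the hypothesis and taking the scalar product with $V$, we get
\begin{equation}\label{ae}
\abs V^2\diver V+\Big(\frac12-\frac1p\Big)V\cdot\nabla\abs V^2=0\qquad\text{almost everywhere.}
\end{equation}
It suffices to prove that $Z\in W^{1,1}_{\rm loc}$. Indeed, \eqref{ae} then says that $\diver Z=0$ almost everywhere in $\{V\neq0\}$, while $DZ=0$ almost everywhere in $\{V=0\}$.

\textbf{Case 1, $p\geq2$.} By the chain rule, $Z\in W^{1,1}_{\rm loc}$, since $\abs V^{1-2/p}\abs{DV}\in L^1_{\rm loc}$.

\textbf{Case 2, $p<2$.} Now the chain rule gives $\nabla h=\abs V^{2/p-1}V\in W^{1,1}_{\rm loc}$, so $D^2h$ exists and is symmetric. For $t>0$, let
\[
Z_t:=\max\{\abs V,t\}^{1-2/p}\,V\in W^{1,2}_{\rm loc}(B_1).
\]
At almost every point of $\{V\neq0\}$, choose coordinates with $e_n=\nabla h/\abs{\nabla h}$. Then \eqref{ae} reads $\Delta h+(p-2)h_{nn}=0$, and
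\[
DZ_t=\kappa\big(\mathrm{Id}+(\vartheta-1)\,e_n\otimes e_n\big)D^2h,\qquad\kappa=\abs{Z_t}/\abs{\nabla h}.
\]
Here $\vartheta=p-1$ if $\abs V>t$, and $\vartheta=p/2$ otherwise. In both cases $p-1\leq\vartheta\leq1$ and $\diver Z_t=\kappa(\vartheta-p+1)h_{nn}$. Hence
\begin{align*}
\tr\big((DZ_t)^2\big)-(\diver Z_t)^2&=\kappa^2\Big(\sum_{i,j<n}h_{ij}^2+2\vartheta\sum_{i<n}h_{in}^2+(p-1)(2\vartheta-p+1)h_{nn}^2\Big)\\
&\geq(p-1)^2\kappa^2\abs{D^2h}^2\geq(p-1)^2\abs{DZ_t}^2.
\end{align*}
The resulting inequality also holds almost everywhere in $\{V=0\}$, where $DZ_t=0$. Its left-hand side equals $\diver(DZ_t\,Z_t-Z_t\diver Z_t)$ in distributions, as it does for every $W^{1,2}$ field. Testing with $\eta^2$, where $\eta\in C_c^\infty(B_1)$, we obtain
\[
\int\eta^2\abs{DZ_t}^2\,dx\leq C\int\abs{\nabla\eta}^2\abs{Z_t}^2\,dx\leq C\int\abs{\nabla\eta}^2\abs{\nabla h}^{2p-2}\,dx.
\]
The right-hand side is independent of $t$, and it is finite because $2p-2<p$. Letting $t\to0$, we conclude that $Z\in W^{1,2}_{\rm loc}(B_1)$.
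\end{proof}

\end{document}
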